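\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{cor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\T}{\mathbf{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{\textbf{Global rigidity for twist maps without periodic points}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be an area-preserving twist map of $\T^2$ without periodic points. Addas-Zanata and Lazaro Aguirre showed that $f$ permutes the leaves of a continuous foliation by Lipschitz graphs. We prove that if $f$ is $C^\infty$ or real-analytic, then so is the foliation, and $f$ is conjugate in the same class to a map $(x,y)\mapsto(x+\ell y+\varphi(y),\,y+\alpha)$. There is no smallness assumption and no arithmetic condition. When the vertical rotation number $\alpha$ is Diophantine, $f$ is conjugate to the affine map $(x+\ell y,\,y+\alpha)$. We also show that in class $C^1$ even a topological conjugacy may fail to exist.

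\medskip
\noindent\textbf{Keywords:} twist maps, vertical rotation set, foliations, smooth conjugacy, complex Burgers equation.
\end{abstract}

\tableofcontents

\section{Introduction}

We study an instance of the following problem:

\smallskip
$\bullet$ When does the rotation set of a surface diffeomorphism determine the map up to a smooth change of coordinates?
\smallskip

On the circle the answer is the theorem of Herman \cite{He} and Yoccoz \cite{Yo}: a $C^\infty$ diffeomorphism with Diophantine rotation number is $C^\infty$-conjugate to a rotation, however far from a rotation it is. For translations of higher-dimensional tori, KAM theory gives only a perturbative version. Here we prove a global theorem on the two-torus, for area-preserving twist maps homotopic to a Dehn twist.

In this homotopy class the rotation set is an interval, and we are concerned with the case where it is a single irrational number $\alpha$. The model is
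\[
\Aff(x,y)=(x+\ell y,\ y+\alpha).
\]
The known general results are topological. If vertical deviations are bounded, the rotation by $\alpha$ is a factor of the map, by J\"ager and Tal \cite{JT} in the conservative case and by Corr\^ea and Kocsard \cite{CK} in general. For area-preserving twist maps, Addas-Zanata and Lazaro Aguirre \cite{AL} proved that there is an invariant continuous foliation by Lipschitz graphs. Assuming that this foliation is also transversally Lipschitz, they deduced that the map is distal and minimal. Their paper leaves open whether the assumption holds, and how far the resemblance to $\Aff$ goes.

Three results on regularity are close to this question. For exact twist maps of the annulus that fix each leaf of a continuous foliation, Arnaud and Zavidovique \cite{AZ} showed that the foliation is $\frac12$-H\"older and has a $C^1$ generating function. Fr\k{a}czek \cite{Fr} reduced ergodic area-preserving diffeomorphisms of $\T^2$ to skew products, assuming linear growth of $Df^n$ in a strong sense. Avila and Krikorian \cite{AK} proved that smooth monotonic $\mathrm{SL}(2,\R)$-cocycles with zero exponent are smoothly conjugate to cocycles of rotations, for all frequencies; there the smooth fibration is given in advance. Our maps have no invariant curves, and neither a smooth fibration nor a bound on $Df^n$ is given. We obtain the following dichotomy.

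\smallskip
\textbf{Classification Result.} \textit{A $C^\infty$ (respectively, real-analytic) area-preserving twist map of the torus either has a periodic point, or is $C^\infty$ (respectively, analytically) conjugate to a map $(x,y)\mapsto(x+\ell y+\varphi(y),\,y+\alpha)$ with $\alpha$ irrational.}

\subsection{Notation and definitions}

\begin{description}
\item[(1)] We write $\T^d=\R^d/\Z^d$, and $p_1,p_2$ for the coordinate projections. Lifts of a torus map $f$ to $\T^1\times\R$ and to $\R^2$ are denoted $\widehat f$ and $\widetilde f$. Class $C^\omega$ means real-analytic.
\item[(2)] A \emph{twist map} is a $C^1$ diffeomorphism of $\T^2$ homotopic to $(x,y)\mapsto(x+\ell y,y)$, with $\ell\in\Z\setminus\{0\}$, such that $\ell\,\partial_y(p_1\circ\widetilde f)>0$ everywhere.
\item[(3)] The \emph{vertical rotation set} $\rho_V(\widehat f)$ consists of the limits of $(p_2\widehat f^{\,n_i}(z_i)-p_2(z_i))/n_i$ with $n_i\to\infty$.
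\item[(4)] An irrational $\alpha$ is \emph{Diophantine} if $\operatorname{dist}(n\alpha,\Z)\ge an^{-b}$ for some $a,b>0$ and all $n\ge1$, and \emph{Liouville} otherwise.
\item[(5)] A homeomorphism $f$ is \emph{distal} if $\inf_n d(f^nz,f^nz')>0$ whenever $z\ne z'$. A \emph{skew rotation} is a map
\begin{equation}\label{skew}
(x,y)\longmapsto(x+\ell y+\varphi(y),\ y+\alpha),\qquad \varphi\in C^0(\T^1,\R).
\end{equation}
Skew rotations are distal.
\item[(6)] The letter $C$ denotes constants that may change from line to line, and $a\asymp b$ means $a/C\le b\le Ca$. A subscript, as in $C_r$ or $O_r(\cdot)$, records a further dependence.
\end{description}

\subsection{Main results}

\begin{main}\label{thm:A}
Let $\star\in\{\infty,\omega\}$, and let $f$ be an area-preserving $C^\star$ twist map with $\rho_V(\widehat f)=\{\alpha\}$, $\alpha\notin\mathbb Q$. Then the invariant foliation of $f$ is $C^\star$. Moreover, there is an area-preserving $C^\star$ diffeomorphism $\Phi$, homotopic to the identity, such that $\Phi\circ f\circ\Phi^{-1}$ is a skew rotation \eqref{skew} with $\varphi$ of class $C^\star$.
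\end{main}

So the Lipschitz hypothesis of \cite{AL} always holds for smooth maps. We also get the analogue of the Herman--Yoccoz theorem.

\begin{cor}\label{cor:B}
Under the hypotheses of Theorem~\ref{thm:A}, if $\alpha$ is Diophantine, then $f$ is conjugate to $\Aff$ by an area-preserving $C^\star$ diffeomorphism. For every Liouville $\alpha$, some $C^\infty$ map satisfying these hypotheses is not topologically conjugate to $\Aff$.
\end{cor}

Theorem~\ref{thm:A} does not extend to the $C^1$ setting of \cite{AL}.

\begin{main}\label{thm:C}
For every irrational $\alpha$ there are area-preserving $C^1$ twist maps, arbitrarily $C^1$-close to $\Aff$ and with vertical rotation set $\{\alpha\}$, that are not distal. They are not topologically conjugate to any skew rotation, and their invariant foliation is not Lipschitz in the sense of \cite{AL}.
\end{main}

\noindent\textit{Proof of the Classification Result.} If $f$ has no periodic point, its vertical rotation set is a single irrational number (Theorem~\ref{thm:AL} below), and Theorem~\ref{thm:A} applies. $\Box$

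\smallskip
We have not determined the least regularity that forces a conjugacy, and we do not treat maps that fail to preserve area.

Section 2 recalls the foliation, embeds $f$ in the flow of a second-order equation and states an energy identity. Section 3 contains the proofs. The central step is in subsections 3.1.1 and 3.1.2, where leaves are approximated by complex solutions of Burgers' equation.

\section{Preliminaries and additional results}

\subsection{The invariant foliation}

The following statement combines the Classification Result of \cite{AL}, its first main theorem, and the parametrization of leaves by their mean height used in the proof of that theorem.

\begin{theorem}[\cite{AL}]\label{thm:AL}
If an area-preserving twist map $f$ has no periodic point, then $\rho_V(\widehat f)=\{\alpha\}$ with $\alpha\notin\mathbb Q$. Whenever $\rho_V(\widehat f)$ has this form, there is a continuous function $g(x,c)$ on $\T^1\times\R$, uniformly Lipschitz in $x$, such that the graphs $\Gamma_c$ of $g(\cdot,c)$ partition the cylinder, and
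\[
\int_{\T^1}g(x,c)\,dx=c,\qquad g(x,c+1)=g(x,c)+1,\qquad \widehat f(\Gamma_c)=\Gamma_{c+\alpha}.
\]
\end{theorem}

Until the end of subsection 3.1, $f$ is as in Theorem~\ref{thm:A}. Conjugating by $(x,y)\mapsto(-x,y)$ if needed, we assume $\ell>0$.

\subsection{Moser's interpolation}

Replace $y$ by the coordinate $v=p_1\widetilde f(x,y)-x$. Then $\widetilde f(x,v)=(x+v,Y(x+v,v))$, where $Y_v>0$ and $Y(x,v)-v$ is $\Z\times\ell\Z$-periodic. We need a variant of a construction of Moser \cite{Mo}. Call a function on $\R\times\T^1\times\R$ \emph{symmetric} if it is invariant under
\[
\Sigma_1(t,x,v)=(t+1,x,v),\qquad \Sigma_2(t,x,v)=(t,x+\ell t,v+\ell).
\]

\begin{lemma}\label{lem:flow}
There is a smooth symmetric function $F$, vanishing for $0\le t\le\frac12$, such that the flow of
\[
X=\partial_t+v\,\partial_x+F\,\partial_v
\]
from time $0$ to time $1$ is $\widetilde f$. The image of $\Gamma_c$ at any time $t$ is the graph of a $K$-Lipschitz function $v=\phi(t,x,c)$, with $K$ independent of $t$ and $c$.
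\end{lemma}

\begin{proof}
For small $\delta>0$ choose a smooth $\beta$ on $[0,1]$ with $\beta=0$ on $[0,1-\delta]$, $\beta(t)=t-1$ near $1$, and $-\delta\le\beta'\le1$. Consider the paths
\[
x(t)=x_1+(t-1)v+\beta(t)\,(Y(x_1,v)-v).
\]
They go from $(x,\dot x)=(x_1-v,v)$ to $(x_1,Y)$. The Jacobian of $(x_1,v)\mapsto(x(t),\dot x(t))$ is $1+\beta'(Y_v-1)+O(\delta)>0$. This map is proper, so it is a diffeomorphism of $\R^2$. Hence $\ddot x=F(t,x,\dot x)$ defines $F$ for $0\le t\le1$. It is $\Sigma_2$-invariant and vanishes near $t=0,1$, and we extend it periodically in $t$.

Along a leaf, $x(0)\mapsto x_1$ is increasing and uniformly bi-Lipschitz, and $v,Y$ are uniformly Lipschitz functions of $x_1$. For $t\le1-\delta$, $x(t)$ is a convex combination of $x(0)$ and $x_1$. For $t\ge1-\delta$, the function $x(t)-x_1$ of $x_1$ has Lipschitz constant $O(\delta)$. In both cases $x_1\mapsto x(t)$ is uniformly bi-Lipschitz, which proves the last claim.
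\end{proof}

The fields $\partial_x,\partial_v,X$ are invariant under $\Sigma_1,\Sigma_2$, and the quotient by these maps is compact. So all their iterates, applied to a smooth symmetric function, are bounded.

We call the graph of $\phi(\cdot,\cdot,c)$ the \emph{leaf $c$}, and write $\mathsf c(t,x,v)$ for the label of the leaf through a point. The function $\phi$ is continuous, increasing in $c$, and locally Lipschitz in $(t,x)$. It satisfies Burgers' equation $\phi_t+\phi\phi_x=F(t,x,\phi)$ almost everywhere, and
\begin{equation}\label{sym}
\phi(t+1,x,c)=\phi(t,x,c+\alpha),\qquad \phi(t,x+\ell t,c+1)=\phi(t,x,c)+\ell .
\end{equation}
The flow carries $dx\,dy$ to a measure $e^{\lambda(t,x,v)}dx\,dv$, which we still call area. Since $f$ preserves area, $\lambda$ is symmetric, and
\begin{equation}\label{area}
X\lambda=-F_v,\qquad \int_{\T^1}\int_{\phi(t,x,c)}^{\phi(t,x,c')}e^\lambda\,dv\,dx=c'-c .
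\end{equation}
Put $d_\eps(t,x,c)=\phi(t,x,c+\eps)-\phi(t,x,c)$. For $0<\eps\le1$, compactness, \eqref{area} and the Lipschitz bound give
\begin{equation}\label{gap}
\inf d_\eps>0,\qquad \int d_\eps\,dx\asymp\eps,\qquad d_\eps\le C\sqrt\eps .
\end{equation}
The gap $d_\eps$ is comparable to the distance to the leaf $c+\eps$, and the flow is uniformly bi-Lipschitz over unit times. So along any orbit $x(t)$ on the leaf $c$,
\begin{equation}\label{comp}
d_\eps(t,x(t),c)\asymp d_\eps(t',x(t'),c)\qquad\text{for }|t-t'|\le1 .
\end{equation}

\subsection{Shear between leaves}

Let $\xi_n(c)$ be the position at time $n$, in the universal cover, of the orbit on the leaf $c$ that starts at $x=0$. Orbits on one leaf keep their order, so the displacement of each of them is within $1$ of $\xi_n(c)$. From $\xi_n(c+1)=\xi_n(c)+n\ell$ we get
\begin{equation}\label{shear}
\int_0^1\bigl(\xi_n(c+\tau)-\xi_n(c)\bigr)\,dc=n\ell\tau .
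\end{equation}
Given an orbit $x(t)$ on the leaf $c$, the area between the leaves $c$ and $c+\eps$ crosses the moving vertical $\{x=x(t)\}$ at the rate
\begin{equation}\label{flux}
\int_{\phi}^{\phi+d_\eps}(v-\phi)\,e^\lambda\,dv\le C\,d_\eps(t,x(t),c)^2 .
\end{equation}

\begin{lemma}\label{lem:shear}
$(1)$ The horizontal distance between lifted orbits on different leaves is unbounded as $t\to+\infty$.

$(2)$ For every orbit $x(t)$ on the leaf $c$ and $0<\eps\le1$,
\[
\int_0^\eps\bigl(\xi_n(c+\tau)-\xi_n(c)\bigr)d\tau\le C\int_0^n d_\eps(t,x(t),c)^2\,dt+C\eps .
\]
\end{lemma}

\begin{proof}
Fix $\tau>0$. The functions $e_k(c)=\xi_k(c+\tau)-\xi_k(c)$ are continuous and $1$-periodic, and $|e_{nk}(c)-\sum_{i<n}e_k(c+ik\alpha)|\le2n$. By equidistribution and \eqref{shear}, $\liminf_n e_{nk}(c)/n\ge k\ell\tau-2$. Taking $k$ large gives (1).

An orbit on the leaf $c+\tau$ crosses the moving vertical only from left to right, and it does so $e_n(c)+O(1)$ times before time $n$. Integrating this number with respect to area and using \eqref{flux} gives (2).
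\end{proof}

\subsection{The Hopf--Pestov identity}

Let $s(t,x,v)$ be the upper right Dini derivative in $x$ of the leaf through $(t,x,v)$, and put $L=\partial_x+s\,\partial_v$. The function $s$ is Borel and symmetric, and $|s|\le K$. At a point, the limits of the slopes of right-hand chords of the leaf form an interval. The derivative of the flow maps it increasingly onto the corresponding interval at the image point. So the direction of $L$ is invariant, and along every orbit
\begin{equation}\label{riccati}
\mathcal R[s]:=Xs+s^2-F_v\,s-F_x=0 .
\end{equation}

Integrating \eqref{riccati} over phase space is Hopf's method \cite{Ho}; see \cite{BP} for Newton's equations. The next lemma is a form of the Mukhometov--Pestov identity; see \cite{PSU}, and \cite{DP} for non-Hamiltonian flows.

\begin{lemma}\label{lem:pestov}
Let $w_1,w_2$ be smooth real functions on $[t_0,t_1]\times\T^1\times\R$. Suppose that $Xw_i$ is bounded and that $\partial_xw_i$, $\partial_vw_i$, $\partial_vXw_i$ are $O(1/(1+|v|))$. Put $Q_t=\iint Lw_1\,\partial_vw_2\,dx\,dv$. Then
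\[
Q_{t_1}-Q_{t_0}=\int_{t_0}^{t_1}\!\!\iint\bigl(Lw_1\,\partial_vXw_2+Lw_2\,\partial_vXw_1-Lw_1\,Lw_2\bigr)\,dx\,dv\,dt .
\]
\end{lemma}

\begin{proof}
We have $[X,\partial_v]=-L+(s-F_v)\partial_v$, and $[X,L]=-sL$ by \eqref{riccati}. Hence
\[
(X+F_v)(Lw_1\,\partial_vw_2)=LXw_1\,\partial_vw_2+Lw_1\,\partial_vXw_2-Lw_1\,Lw_2 .
\]
Here $s$ is differentiated only along orbits, and $F_v=\operatorname{div}X$. The difference $LXw_1\,\partial_vw_2-Lw_2\,\partial_vXw_1$ is the Jacobian of $(Xw_1,w_2)$ in $(x,v)$. Its integral against a cutoff $\chi(v/R)$ equals $\iint\partial_v[\chi(v/R)]\,Xw_1\,\partial_xw_2=O(1/R)$. Multiply the displayed equality by this cutoff, integrate, and let $R\to\infty$.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:A}}

\emph{Sketch of the proof.} The function $w=\log|v-\phi(t,x,c)|$ satisfies $Lw=\sigma$ and $\partial_vXw=G$, where
\begin{equation}\label{sigmaG}
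\sigma=\frac{s(t,x,v)-\phi_x}{v-\phi},\qquad G=\partial_v\,\frac{F(t,x,v)-F(t,x,\phi)}{v-\phi}.
\end{equation}
The point is that $G$ is a smooth function of $\phi$ and contains no derivative of $\phi$. (This is related to the commutator formula of Pestov and Uhlmann \cite{PU} for the fibrewise Hilbert transform.) Formally, Lemma~\ref{lem:pestov} then shows that $\sigma$ is as regular in $c$ as $\phi$ is, and this starts a bootstrap.

The difficulty is that $w$ is singular on the leaf, and it is not even clear that $\sigma\in L^2$. We prove this first, by replacing $\phi$ with a solution $\zeta$ of Burgers' equation that takes values in the upper half-plane. We then justify the formal estimate, and show in turn that the foliation is Lipschitz, smooth and, when $f$ is analytic, analytic.

\subsubsection{Complex solutions of Burgers' equation}

Fix a small $\kappa>0$, depending only on $F$ and $\lambda$. Choose $m_*>0$ and a smooth $\vartheta:(0,\infty)\to[0,1]$ with $\vartheta=1$ on $(0,m_*]$, $\vartheta=0$ on $[\kappa,\infty)$ and $|m\vartheta'(m)|\le\kappa$. For $\zeta(t,x)=u+im$ with $m>0$, put $D=\partial_t+u\,\partial_x$ and consider the system
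\begin{equation}\label{system}
Du=\vartheta(m)F+mm_x,\qquad D\mu=-\mu u_x,\qquad\text{where }\mu=m\,e^{\vartheta(m)\lambda}.
\end{equation}
Here $F$, $\lambda$ and their derivatives are evaluated at $(t,x,u)$. The quantity $a=\partial\log\mu/\partial\log m=1+m\vartheta'\lambda$ lies in $[\frac12,2]$, so $\mu$ determines $m$.

For $F=\lambda=0$, \eqref{system} is the equation $\zeta_t+\zeta\zeta_x=0$. Systems of this kind arise as planning problems in mean field games \cite{MM}, and the Lagrangian equation below is modelled on \cite{CMP}. With a potential, bounds on the inverse of the density were obtained in \cite{BFG} under a smallness assumption. Here the bounded solution $s$ of \eqref{riccati} replaces smallness.

\begin{proposition}\label{prop:complex}
For every integer $N\ge1$ and $0<\eta<m_*e^{-\sup|\lambda|}$, system \eqref{system} has a smooth solution on $[0,N]\times\T^1$ with $0<m\le\kappa$, and with $\mu=\eta$ at $t=0$ and $t=N$.
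\end{proposition}

\begin{proof}
We look for the trajectories $x=\gamma(t,\theta)$ of $D$, with $\gamma-\theta$ periodic in $\theta$ and $\gamma_\theta>0$. Setting $u=\gamma_t$ and $\mu=\eta/\gamma_\theta$ solves the second equation. The first becomes
\begin{equation}\label{lagr}
\gamma_{tt}+\frac{m^2\vartheta\lambda_v}{a\gamma_\theta}\,\gamma_{t\theta}+\frac{m^2}{a\gamma_\theta^2}\,\gamma_{\theta\theta}=\vartheta F-\frac{m^2\vartheta\lambda_x}{a}.
\end{equation}
This equation is elliptic, because $m<\kappa$ wherever $\vartheta\ne0$, and its right side is bounded. We impose $\gamma=\theta$ at both ends of the time interval.

We deform the problem in two stages. First shrink the time interval from $[0,N]$ to $[0,\frac12]$, where $F=0$. Then replace $\lambda$ by $\tau\lambda$, with $\tau$ going from $1$ to $0$. The bounds below hold for all smooth solutions along this path, and may depend on $N$ and $\eta$.

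\step{Part 1. Upper bound.} The set $\{m>\kappa\}=\{\mu>\kappa\}$ does not reach the ends of the time interval. On it, $y=\gamma_\theta$ satisfies $y_{tt}+(\eta^2y^{-4}y_\theta)_\theta=0$, and $y=\eta/\kappa$ on its boundary. By the maximum principle the set is empty.

\step{Part 2. Lower bound.} Solve $\mathcal R[\varsigma]=0$ along the orbits of $X$ with $\varsigma=K$ at $t=0$. The solution is bounded above and stays above $s$, so it exists on $[0,N]$. By continuous dependence and compactness modulo $\Sigma_2$, there are $\delta_0>0$ and a smooth $\Sigma_2$-invariant function $\varsigma$ with $\mathcal R[\varsigma]=-\delta_0$ for $0\le t\le N$. Define $B$ by $XB=\varsigma$ and $B|_{t=0}=0$. Put
\[
\nu=\log m,\qquad b=B+\lambda,\qquad P=mm_x=m^2\nu_x,\qquad Z=\log\mu+B(t,x,u).
\]
Suppose that $Z$ has an interior minimum at which $m$ is very small. Near that point $\vartheta=1$ and $Z=\nu+b$, so
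\begin{equation}\label{Zfirst}
DZ=-u_x+\varsigma+B_vP,\qquad Z_x=\nu_x+b_x+b_vu_x,\qquad Du_x=F_x+F_vu_x-u_x^2+P_x .
\end{equation}
At the minimum, these equations give $u_x=\varsigma+O(m^2)$ and $\nu_x=O(1)$; also $D\nu=-Db=O(1)$. Differentiating the first two and evaluating at the minimum, we find
\begin{align*}
D^2Z&=\mathcal R[\varsigma]-P_x+B_v\,DP+O(m^2), & Z_{xx}&=\nu_{xx}+b_vu_{xx}+O(1),\\
DZ_x&=-u_{xx}+B_vP_x+O(1), & DZ_x&=D\nu_x+b_vP_x+O(1).
\end{align*}
Moreover $P_x=m^2(\nu_{xx}+O(1))$ and $DP=m^2(D\nu_x+O(1))$. Eliminating $u_{xx}$, $\nu_{xx}$ and $D\nu_x$ gives
\[
D^2Z+O(m^2)\,DZ_x+m^2\bigl(1+O(m^2)\bigr)Z_{xx}=-\delta_0+O(m^2).
\]
For small $m$, the left side pairs the Hessian of $Z$ with a positive definite matrix. So it is nonnegative, which is a contradiction. Therefore the minimum of $Z$ is attained either where $\mu=\eta$ or where $m$ exceeds a fixed positive number. This gives $\mu\ge\delta$ for a fixed $\delta>0$.

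\step{Part 3. Existence.} By Parts 1 and 2, \eqref{lagr} is uniformly elliptic on solutions. Comparison with a concave quadratic function of $t$ bounds $\gamma-\theta$. In two variables, uniform ellipticity and a bounded right side give a $C^{1,\beta}$ bound up to the boundary, for some $\beta>0$, with no continuity assumption on the coefficients \cite[\S12.2]{GT}. So $\|\gamma-\theta\|_{C^{1,\beta}}<M$ along the path.

Rescale time so that the interval is fixed. On the closure of the open set
\[
\{\,\eta/(2\kappa)<\gamma_\theta<2\eta/\delta,\ \ \|\gamma-\theta\|_{C^{1,\beta}}<M\,\},
\]
consider the map sending $\gamma$ to the solution of the linear Dirichlet problem obtained by freezing the coefficients and the right side of \eqref{lagr} at $\gamma$. By Schauder theory these maps form a compact homotopy whose fixed points are smooth. No fixed point lies on the boundary of the set. At the end of the path the right side vanishes, so the map is constant, with value $\theta$. The Leray--Schauder degree is therefore $1$, and the original problem has a solution.
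\end{proof}

\subsubsection{Finiteness of the energy}

Let $\mathcal H$ be the space of functions of $(t,x,v,c)$, $0\le t\le1$, that are invariant under $(x,v,c)\mapsto(x+\ell t,v+\ell,c+1)$ and square integrable over $0\le c\le1$. The translations $T_\tau$ in the variable $c$ form a strongly continuous unitary group on $\mathcal H$. The function $G$ of \eqref{sigmaG} and all its derivatives with respect to $\phi$ are $O(1/(1+|v-\phi|))$. In particular $G\in\mathcal H$.

\begin{proposition}\label{prop:energy}
The function $\sigma$ belongs to $\mathcal H$.
\end{proposition}

\begin{proof}
Take the solution of Proposition~\ref{prop:complex} with $N=2n$ and $\eta=1/n$, for large $n$. Then $\int\mu\,dx=\eta$ at all times, so $\int m\,dx\le C/n$.

\step{Part 1. The energy of $\zeta$.} Let $w=\log(v-\zeta)$, so that $Lw=(s-\zeta_x)/(v-\zeta)$, and let $\mathcal E(t)=\iint|Lw|^2dx\,dv$. With the Poisson average $\bar s=\frac m\pi\int s\,|v-\zeta|^{-2}dv\in[-K,K]$, Jensen's inequality gives
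\begin{equation}\label{jensen}
\int|Lw|^2dv\ge\frac\pi m\,|\zeta_x-\bar s|^2 .
\end{equation}
Define $E$ by $\zeta_t+\zeta\zeta_x=F(u)+imF_v(u)+E$, that is, $E=(\vartheta-1)F+im(D\log m+u_x-F_v)$. By \eqref{area} and \eqref{system},
\[
a\,D\log m=-u_x+\vartheta F_v-\vartheta\lambda_v\bigl((\vartheta-1)F+mm_x\bigr).
\]
So $E=-i\lambda_vm^2m_x$ where $m\le m_*$, and $|E|\le C+C\kappa m|\zeta_x|$ elsewhere. In both cases
\[
|E|\le C\kappa\,m\,|\zeta_x-\bar s|+C_\kappa m^2 .
\]
A direct computation gives
\[
\partial_vXw=\partial_v\,\frac{F(v)-F(u)-F_v(u)(v-u)}{v-\zeta}+\frac{E}{(v-\zeta)^2}.
\]
The first term is $O(1/(1+|v-u|))$, and $\int|v-\zeta|^{-4}dv=\pi/(2m^3)$. Using \eqref{jensen} we obtain $\iint|\partial_vXw|^2dx\,dv\le C\kappa^2\mathcal E+C_\kappa$. Apply Lemma~\ref{lem:pestov} to the real and imaginary parts of $w$ and add. Since $\kappa$ is small,
\[
\frac14\int_0^N\mathcal E\,dt\le C_\kappa N+Q_0-Q_N,\qquad Q_t=\pi\int\frac{\bar s-u_x}{m}\,dx .
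\]
At $t=0$ and $t=N$ we have $1/m=ne^\lambda$ and $e^\lambda=\partial y/\partial v$, where $y(x,v)$ is the original coordinate. So $\int e^\lambda u_x\,dx=-\int y_x(x,u)\,dx$ is bounded, and $|Q_0|+|Q_N|\le Cn$. Hence $\int_0^{2n}\mathcal E\,dt\le C_0n$, with $C_0$ independent of $n$.

There is an integer $k\in[0,n]$ such that $\int_k^{k+j}\mathcal E\,dt\le C_0j$ for all integers $1\le j\le n$. Otherwise we could cover $[0,n]$ by consecutive subintervals of $[0,2n]$ on each of which $\mathcal E$ has mean greater than $C_0$. Applying powers of $\Sigma_1$ and $\Sigma_2$, we get a solution $\zeta_n=u_n+im_n$ with
\begin{equation}\label{windows}
\int_0^j\mathcal E\,dt\le C_0\,j\quad(1\le j\le n),\qquad 0\le\int u_n(0,x)\,dx<\ell .
\end{equation}

\step{Part 2. The limit is a leaf.} Work on a fixed set $[0,j]\times\T^1$. By \eqref{jensen}, $\partial_x\zeta_n$ is bounded in $L^2$. Since $\int m_n\,dx\le C/n$, the Cauchy--Schwarz inequality also gives $\partial_x\zeta_n-\bar s\to0$ in $L^2_tL^1_x$. The mean $\int u_n\,dx$ has bounded time derivative $\int\vartheta F\,dx$. It follows that $\sup_x|u_n|$ is bounded, up to an error that tends to $0$ in $L^2_t$. By \eqref{system}, $u_n$ is then bounded in $W^{1,1}$.

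So along a subsequence $u_n\to u$ and $m_n\to0$, almost everywhere and in $L^2_{\rm loc}$, and $\partial_xu_n\to u_x$ weakly in $L^2_{\rm loc}$. The limit is locally bounded and satisfies $|u_x|\le K$ and $u_t+uu_x=F(t,x,u)$ on $[0,\infty)\times\T^1$. Hence $u$ is locally Lipschitz, and the solutions of $\dot x=u(t,x)$ are orbits of $X$. They keep their order, so they stay a bounded distance apart. By Lemma~\ref{lem:shear}(1), $u=\phi(\cdot,\cdot,c_*)$ for some $c_*$.

\step{Part 3. Semicontinuity.} Let $\mathcal J(c)=\int_0^1\!\iint\sigma^2\,dx\,dv\,dt\in[0,\infty]$, a $1$-periodic function. For $R>0$, the functions $(s-\partial_xu_n)\min(|v-\zeta_n|^{-1},R)$ converge weakly in $L^2_{\rm loc}$ to $(s-u_x)\min(|v-u|^{-1},R)$. Letting $R\to\infty$, \eqref{windows} and \eqref{sym} give
\[
\sum_{i<j}\mathcal J(c_*+i\alpha)\le C_0\,j\qquad\text{for all }j\ge1 .
\]
The same truncation shows that $\mathcal J$ is lower semicontinuous. So equidistribution gives $\int_0^1\mathcal J\,dc\le C_0$.
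\end{proof}

\subsubsection{A linear inequality}

\begin{proposition}\label{prop:linear}
If $S$ is a finite real linear combination of translations $T_\tau$, then $\|S\sigma\|\le2\|SG\|$ in $\mathcal H$.
\end{proposition}

\begin{proof}
It suffices to prove that
\begin{equation}\label{bilinear}
\langle\sigma,T_\tau\sigma\rangle=\langle\sigma,T_\tau G\rangle+\langle G,T_\tau\sigma\rangle
\end{equation}
for $\tau\ne0$. Indeed, \eqref{bilinear} then holds for $\tau=0$ by continuity, and it gives $\|S\sigma\|^2=2\langle S\sigma,SG\rangle$.

Fix $\tau\ne0$, and use indices $1$ and $2$ for the leaves $c$ and $c+\tau$. Let $\Theta$ be smooth and even, equal to $0$ near $0$ and to $1$ outside $[-1,1]$. For small $r>0$ let $\Lambda'(z)=\Theta(z/r)/z$, and put $w_i=\Lambda(v-\phi_i)$ and $\Theta_i=\Theta((v-\phi_i)/r)$. By Burgers' equation,
\[
Lw_i=\Theta_i\sigma_i,\qquad Xw_i=\Theta_iR_i,\qquad R_i=\frac{F(v)-F(\phi_i)}{v-\phi_i}-\partial_x\phi_i,\qquad\partial_vR_i=G_i .
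\]
Lemma~\ref{lem:pestov} holds for $w_1,w_2$. To see this, mollify $\phi_i$ in $(t,x)$. The right side converges by dominated convergence, and $Q_t$ converges because it is affine in $\partial_x\phi_1$.

By \eqref{sym}, $Q_1(c)=Q_0(c+\alpha)$, and $Q_0$ is bounded and $1$-periodic. Integrating the identity over $0\le c\le1$ therefore gives
\[
\langle\Theta_1\sigma_1,\Theta_2\sigma_2\rangle=\langle\Theta_1\sigma_1,\ \Theta_2G_2+R_2\partial_v\Theta_2\rangle+\langle\Theta_2\sigma_2,\ \Theta_1G_1+R_1\partial_v\Theta_1\rangle .
\]
Let $r\to0$. By Proposition~\ref{prop:energy}, the terms without $\partial_v\Theta_i$ converge to those of \eqref{bilinear}.

The two leaves are uniformly separated. So on the set $\{|v-\phi_2|\le r\}$ we have $\Theta_1=1$, and $\sigma_1R_2$ differs from a function independent of $v$ by at most $C_\tau(|s-\partial_x\phi_2|+r)\le C_\tau r(|\sigma_2|+1)$. Since $\int\partial_v\Theta_2\,dv=0$ and $|\partial_v\Theta_2|\le C/r$,
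\[
|\langle\Theta_1\sigma_1,R_2\partial_v\Theta_2\rangle|\le C_\tau\int_{\{|v-\phi_2|\le r\}}(|\sigma_2|+1)\longrightarrow0 .
\]
The remaining term is symmetric.
\end{proof}

\subsubsection{The foliation is Lipschitz}

From now on $\E$ denotes integration over $(t,c)\in[0,1]^2$. For functions of $(t,c)$ or $(t,x,c)$, $\|\cdot\|$ denotes the corresponding $L^2$ norm.

We use Proposition~\ref{prop:linear} in two ways. Let $S$ involve only translations with $|\tau|\le1$, and put $W=S\log|v-\phi|$, so that $LW=S\sigma$.

\emph{Far from the leaf.} Fix $h_0>1+2\sup d_1$. For some $h\in[h_0,h_0+1]$, the restriction of $LW$ to $v=\phi+h$ has norm at most $2\|SG\|$. Denoting this restriction by $\sharp$, we get
\begin{equation}\label{far}
\|\partial_x(W^\sharp)\|\le2\|SG\|+2K\|(\partial_vW)^\sharp\| .
\end{equation}

\emph{Near the leaf.} Suppose that the translations satisfy $|\tau|<r/2$. For $c'\in[c+r,c+2r]$, let $W^\flat$ be the restriction of $W$ to $v=\phi(t,x,c')$. Then $\partial_x(W^\flat)=LW$ for almost every $x$. Once $\phi$ is known to be absolutely continuous in $c$, with derivative $\rho$, a change of variables gives
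\begin{equation}\label{near}
\E\int_{c+r}^{c+2r}\!\!\int\bigl(\partial_x(W^\flat)\bigr)^2\rho(t,x,c')\,dx\,dc'\le4\|SG\|^2 .
\end{equation}

\begin{proposition}\label{prop:lip}
We have $d_\eps\asymp\eps$, uniformly in $(t,x,c)$ and $0<\eps\le1$.
\end{proposition}

\begin{proof}
\textit{Part 1. First differences.} Take $S=T_\eps-1$. Then $W^\sharp=\log(1-d_\eps/h)$, and \eqref{far} gives $\|\partial_xd_\eps\|\le C\|d_\eps\|$. Let $d^*=\max_xd_\eps$. Integrating $\partial_x(d_\eps^{3/2})$ and using \eqref{gap}, we have $(d^*)^3\le C\eps\int(\partial_xd_\eps)^2dx+C\eps^3$. Also $\|d_\eps\|^2\le C\eps\,\E d^*$. So $\E(d^*)^3\le C\eps^2\,\E d^*+C\eps^3$. By H\"older's inequality and \eqref{gap},
\begin{equation}\label{first}
\E(d^*)^3\le C\eps^3,\qquad \E(d^*)^4\le C\eps^{7/2},\qquad\|d_\eps\|+\|\partial_xd_\eps\|\le C\eps .
\end{equation}
Hence, for almost every $t$, the map $c\mapsto\phi(t,\cdot,c)\in H^1(\T^1)$ is absolutely continuous, with derivative $\rho\in L^2_{t,c}H^1_x$. In particular $d_\eps/\eps\to\rho$ uniformly in $x$ for almost every $(t,c)$, and $\E\max_x|d_\eps/\eps-\rho|^2\to0$.

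\step{Part 2. Many leaves have $\rho>0$.} Let $\underline d(c)=\liminf_{\eps\to0}\eps^{-1}\min_xd_\eps(0,x,c)$. By \eqref{comp}, $\underline d(c+\alpha)\asymp\underline d(c)$, and $\min_x\rho(t,x,c)\asymp\underline d(c)$ for almost every $(t,c)\in[0,1]^2$.

Suppose that $\underline d=0$ almost everywhere. Then almost every leaf contains a point where $d_\eps=o(\eps)$. By \eqref{comp}, $\rho$ vanishes at almost all times along the orbit of that point. Apply Lemma~\ref{lem:shear}(2) to this orbit, integrate in $c$ and use \eqref{shear}:
\[
\tfrac12n\ell\eps^2\le Cn\eps^2\,\E\max_x|d_\eps/\eps-\rho|^2+C\eps .
\]
Letting $n\to\infty$ and then $\eps\to0$ gives a contradiction. So there is a set $\mathcal G\subset\T^1$, of measure $2g_0>0$, such that $\rho\ge1/C$ for all $c\in\mathcal G$, all $x$ and almost all $t\in[0,1]$.

\step{Part 3. Second differences.} Take $S=T_\eps+T_{-\eps}-2$, and put
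\[
\psi=S\phi,\qquad q=\max_x(d_\eps^2+d_{-\eps}^2),\qquad A=\|\psi\|+\eps^{7/4}.
\]
By \eqref{first}, $\|q\|\le C\eps^{7/4}$. Taylor's formula and \eqref{far} give
\begin{equation}\label{second}
\|SG\|\le CA,\qquad W^\sharp=-\psi/h+O(q),\qquad\|\partial_x(W^\sharp)\|\le CA .
\end{equation}
We shall prove that $A\le C\eps^{7/4}$. Define
\[
\chi=\int_\phi^{\phi+d_\eps}e^\lambda dv-\int_{\phi+d_{-\eps}}^{\phi}e^\lambda dv=e^{\lambda(t,x,\phi)}\psi+O(q),\qquad
\omega(t,c)=\max_{x_1,x_2}\Bigl|\int_{x_1}^{x_2}\chi\,dx\Bigr| .
\]
By \eqref{area}, $\int\chi\,dx=0$. (A primitive of $\chi$ is a second difference of the generating function of the foliation, of the kind used by Evans and Gomes \cite{EG}.) Integration by parts gives $|\int\chi W^\sharp dx|\le\omega\int|\partial_x(W^\sharp)|\,dx$. With \eqref{second}, this yields $\|\psi\|^2\le C(\|\omega\|+\eps^{7/4})A$, and so
\begin{equation}\label{Aomega}
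A\le C\|\omega\|+C\eps^{7/4}.
\end{equation}
The advantage of $\omega$ is that it is almost invariant. Letting $x_1$ and $x_2$ follow orbits on the leaf $c$ and using \eqref{flux}, we get
\begin{equation}\label{transport}
|\omega(t,c)-\omega(t',c)|\le C\int_t^{t'}q(t'',c)\,dt''\qquad(t<t').
\end{equation}

Fix a small $r>0$, and let $\eps<r/2$ and $c'\in[c+r,c+2r]$. Then $\chi=-e^\lambda d_{c'-c}\,W^\flat+O_r(q)$. The weight $e^\lambda d_{c'-c}$ is positive, with integral at most $Cr$, and $\chi$ has mean zero. Therefore
\[
\omega\le\int|\chi|\,dx\le Cr\int|\partial_x(W^\flat)|\,dx+C_rq .
\]
Let $\mathcal O_r\subset\T^1$ be the open set of those $c$ for which $\mathcal G\cap[c+r,c+2r]$ has measure greater than $r/2$. For $c\in\mathcal O_r$, square the last inequality and average over $c'\in\mathcal G\cap[c+r,c+2r]$. By \eqref{near},
\[
\E(\mathbf 1_{\mathcal O_r}\omega^2)\le CrA^2+C_r\eps^{7/2}.
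\]
By Lebesgue's density theorem, $\mathcal O_r$ has measure greater than $g_0$ for small $r$. By unique ergodicity of the rotation, there is $n=n(r)$ such that, for every $c$, at least $g_0n$ of the points $c+i\alpha$, $0\le i<n$, lie in $\mathcal O_r$. Use \eqref{transport} to compare $\omega(t,c)$ with $\omega(t+i,c)=\omega(t,c+i\alpha)$, and average over these $i$. This gives
\[
\|\omega\|^2\le\frac2{g_0}\,\E(\mathbf 1_{\mathcal O_r}\omega^2)+C_r\|q\|^2\le CrA^2+C_r\eps^{7/2},
\]
where $C$ does not depend on $r$. For $r$ small enough, \eqref{Aomega} now gives $A\le C\eps^{7/4}$. By \eqref{second},
\begin{equation}\label{besov}
\bigl\|\max_x|\psi|\bigr\|\le C\eps^{7/4}.
\end{equation}

\step{Part 4. Conclusion.} View $\phi$ as a continuous function of $c$ with values in $L^2([0,1],C^0(\T^1))$. Let $k_\eps$ be an even mollifier in $c$ at scale $\eps$. Then $\phi*k_\eps-\phi$ is an average of second differences, so $\phi*(k_\eps-k_{2\eps})$ is $O(\eps^{7/4})$ in $L^2_{\rm loc}$ by \eqref{besov}. Convolving with $(k_\eps+k_{2\eps})'$, whose $L^2$ norm is $O(\eps^{-3/2})$, shows that
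\[
\partial_c(\phi*k_\eps*k_\eps-\phi*k_{2\eps}*k_{2\eps})=O(\eps^{1/4})\quad\text{uniformly in }c .
\]
Summing over dyadic $\eps$, we see that this vector-valued function is $C^1$. So $\int_0^1\max_xd_\eps\,dt\le C\eps$ for all $c$.

The function $c\mapsto\int_0^1\min_x\rho\,dt$ is now continuous, and it is comparable to $\underline d$ everywhere. The set where it is positive is open, invariant under the rotation and, by Part 2, nonempty. So this set is $\T^1$, and $\int_0^1\min_xd_\eps\,dt\ge\eps/C$ for all $c$. By \eqref{comp}, both bounds hold at each time.
\end{proof}

\subsubsection{Smoothness}

We use the following consequence of the Gagliardo--Nirenberg inequalities. On a bounded interval, if $\rho$ is bounded and $j_1+\dots+j_p\le n$, then
\begin{equation}\label{GN}
\|\partial^{j_1}\rho\cdots\partial^{j_p}\rho\|_{L^2}\le C\|\rho\|_{L^\infty}^{p-1}\|\rho\|_{H^n}.
\end{equation}
We apply it in the variable $c$, for fixed $(t,x)$.

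\begin{proposition}\label{prop:smooth}
The function $\mathsf c$ is $C^\infty$, and $\partial_v\mathsf c\asymp1$.
\end{proposition}

\begin{proof}
We first show by induction that $\|\partial_c^k\phi\|<\infty$ for all $k\ge1$. The case $k=1$ is Proposition~\ref{prop:lip}. Assume the claim up to $k$, and put $S=(T_\eps-1)\partial_c^k$ and $\psi=S\phi$.

For a smooth function $\Psi$ we have $\partial_c^k\Psi(\phi)=\Psi'(\phi)\partial_c^k\phi+\mathcal N$. The derivative $\partial_c\mathcal N$ is a combination of products as in \eqref{GN} with $n=k-1$, whose coefficients are derivatives of $\Psi$. Since $\rho$ is bounded, there is a function $q(t,x,c)$, independent of $\Psi$, such that
\begin{equation}\label{paralin}
|S\Psi(\phi)-\Psi'(\phi)\psi|\le\|\Psi'\|_{C^k}\,q,\qquad\|q\|\le C\eps .
\end{equation}
Here the $C^k$ norm is taken on $[\phi,\phi+d_\eps]$. Let $\eps<r/4$ and $c'\in[c+r,c+2r]$. Apply \eqref{paralin} to $G$, to $\log(\phi(t,x,c')-\,\cdot\,)$, and to a primitive of $e^\lambda$, using \eqref{area} in the last case:
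\[
\|SG\|\le C\|\psi\|+C\eps,\qquad\psi=-d_{c'-c}\,W^\flat+O_r(q),\qquad\int e^\lambda\psi\,dx=O\Bigl(\int q\,dx\Bigr).
\]
Let $\overline W$ be the mean of $W^\flat$ in $x$. Since $d_{c'-c}\asymp r$, the last two relations give
\[
\int\psi^2dx\le Cr^2\int(W^\flat-\overline W)^2dx+C_r\int q^2dx .
\]
By \eqref{near}, Poincar\'e's inequality and $\rho\asymp1$,
\[
\E\int_{c+r}^{c+2r}\!\!\int(W^\flat-\overline W)^2dx\,dc'\le C\|SG\|^2 .
\]
This holds first with $\partial_c^k$ replaced by a difference quotient, and then for $S$ by passing to the limit in $L^2$. Averaging over $c'$, we get $\|\psi\|^2\le Cr\|\psi\|^2+C_r\eps^2$. For small $r$ this gives $\|\psi\|\le C\eps$, which completes the induction.

The function $\mathsf c(t,x,\cdot)$ is the inverse of $\phi(t,x,\cdot)$. By \eqref{GN} and $\rho\asymp1$, every derivative $\partial_v^k\mathsf c$ is locally square integrable in $(t,x,v)$. For $0\le t\le\frac12$ we have $F=0$, so $\mathsf c(t,x,v)=\mathsf c(0,x-tv,v)$. Hence
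\[
(\partial_v-t\,\partial_x)^k\,\mathsf c(0,\cdot,\cdot)\in L^2_{\rm loc}\qquad\text{for almost every }t\in[0,\tfrac12].
\]
For $k+1$ distinct values of $t$, these operators span all partial derivatives of order $k$. So $\mathsf c(0,\cdot,\cdot)$ lies in every local Sobolev space, and is smooth. Since $X\mathsf c=0$, so is $\mathsf c$.
\end{proof}

\subsubsection{Analyticity}

Suppose now that $f$ is real-analytic. We extend the leaves to complex values of $c$ and apply Schwarz reflection, an idea used for cocycles in \cite{AK}.

\begin{proposition}\label{prop:analytic}
The function $\mathsf c(0,\cdot,\cdot)$ is real-analytic.
\end{proposition}

\begin{proof}
By the construction in Lemma~\ref{lem:flow}, $\lambda$ extends holomorphically in $v$ to a fixed strip, smoothly in $(t,x)$. Take an orbit $x_0(t)$ on the leaf $0$, and replace $(x,v)$ by $(x-x_0(t),v-\dot x_0(t))$. For bounded $v$ and $|c|\le2$, the functions $\lambda$ and $\phi$ are now bounded, with all their derivatives, uniformly in $t\in\R$. Put
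\[
p=\int_{\phi(t,x,0)}^ve^\lambda\,dv',\qquad H=\int_{\phi(t,x,0)}^vv'e^\lambda\,dv' .
\]
Then $H$ is a function of $(t,x,p)$, holomorphic in $p$, with $H_{pp}=e^{-\lambda}$. On the leaf $c$, these quantities define functions $p(t,x,c)$ and $h=H(p)$. By \eqref{area} and Burgers' equation,
\begin{equation}\label{cons}
\partial_tp+\partial_x[H(p)]=0,\qquad\int p\,dx=c .
\end{equation}
Moreover $\partial_cp\asymp1$.

For small $\eta>0$, let $\tilde p$ and $\tilde h$ be the Taylor polynomials of degree $9$ of $p$ and $h$ at $c$, evaluated at $c+i\eta$. Then $\tilde p_t+\tilde h_x=0$ and $\int\tilde p\,dx=c+i\eta$, and $\tilde h-H(\tilde p)$ is $O(\eta^{10})$ with its derivatives. The function $\tilde p+U_x$ solves \eqref{cons} with parameter $c+i\eta$ provided that
\begin{equation}\label{HJ}
U_t+H(\tilde p+U_x)-\tilde h=0 .
\end{equation}
We solve this in the space $\mathcal B$ of complex functions on $\R\times\T^1$, modulo constants, whose gradient lies in the space $C^{1/2}$ of bounded, uniformly $\frac12$-H\"older functions.

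Up to $O(\eta^{10})$, the linear part of \eqref{HJ} is $\mathcal Z=\partial_t+(\tilde h_c/\tilde p_c)\partial_x$, and $\operatorname{Im}(\tilde h_c/\tilde p_c)\asymp\eta$. The closed form $\tilde p_c\,dx-\tilde h_c\,dt$ has a primitive $z$ with $z(t,x+1)=z(t,x)+1$ and $\|(dz)^{-1}\|\le C/\eta$. So $z$ is a diffeomorphism from $\R\times\T^1$ onto $\mathbb C/\Z$. It satisfies $\mathcal Zz=0$, so $\mathcal Z=(\mathcal Z\bar z)\,\partial_{\bar z}$, with $|\mathcal Z\bar z|\asymp\eta$.

On $\mathbb C/\Z$, the operator $\partial_{\bar z}$ is an isomorphism from $\mathcal B$ to $C^{1/2}$. It is injective by Liouville's theorem. To invert it, integrate the means over the circles $\operatorname{Im}z=\mathrm{const}$, and convolve the rest with the Cauchy kernel $\cot\pi z$, which tends exponentially to constants at both ends. Changing coordinates, we get $\|\mathcal Z^{-1}\|\le C\eta^{-3}$.

By the contraction principle, \eqref{HJ} has a unique solution with $\|U\|_{\mathcal B}\le\eta^4$, and this solution is $O(\eta^7)$. Thus \eqref{cons} with parameter $c+i\eta$ has exactly one solution $p^{c+i\eta}$ within distance $\eta^5$ of $\tilde p$ in $C^{1/2}$. The linearized equation at this solution is invertible. Apply the holomorphic implicit function theorem to
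\[
U_t+H(p^{c+i\eta}+\tau+U_x)-H(p^{c+i\eta})=0,\qquad\tau\in\mathbb C\text{ small}.
\]
Together with uniqueness, it shows that $p^{c+i\eta}$ is holomorphic in $c+i\eta$ for $|c|<2$ and $0<\eta<\eta_0$.

As $\eta\to0$, $p^{c+i\eta}$ tends uniformly to the real function $p(\cdot,\cdot,c)$. By Schwarz reflection, $p$ has a bounded holomorphic extension in $c$ to a neighborhood of $[-1,1]$ that does not depend on $(t,x)$. So $\mathsf c$ is analytic in $v$, uniformly in $(t,x)$. In the original coordinates, the times $t=0$ and $t=\frac12$ give
\[
|\partial_v^k\,\mathsf c(0,\cdot,\cdot)|+|(\partial_v-\tfrac12\partial_x)^k\,\mathsf c(0,\cdot,\cdot)|\le C^kk!\qquad(k\ge1).
\]
Such bounds in two independent directions imply joint analyticity \cite{Br}.
\end{proof}

\paragraph{Conclusion of the proof of Theorem~\ref{thm:A}.}
By Propositions~\ref{prop:smooth} and~\ref{prop:analytic}, the function $g$ of Theorem~\ref{thm:AL} is $C^\star$, with $\partial_cg>0$ and $\int\partial_cg\,dx=1$. Define
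\[
\Phi(x,g(x,c))=(\theta,c),\qquad\theta=\int_0^x\partial_cg(x',c)\,dx' .
\]
This map commutes with integer translations, so it is a $C^\star$ diffeomorphism of $\T^2$ homotopic to the identity. It preserves area, since $d\theta\wedge dc=\partial_cg\,dx\wedge dc=dx\wedge dy$. The map $\Phi f\Phi^{-1}$ preserves area and has second coordinate $c+\alpha$. So its first coordinate has $\theta$-derivative $1$, and by the homotopy class it equals $\theta+\ell c+\varphi(c)$ with $\varphi$ periodic. \qed

\subsection{Proof of Corollary~\ref{cor:B}}

By Theorem~\ref{thm:A} we may assume that $f$ has the form \eqref{skew}. Conjugating by a vertical translation, we may assume that $\int\varphi=0$. If $\alpha$ is Diophantine, Fourier series give a $C^\star$ function $b$ with $\varphi(y)=b(y+\alpha)-b(y)$. Then $(x,y)\mapsto(x-b(y),y)$ conjugates $f$ to $\Aff$.

If $\alpha$ is Liouville, choose large increasing integers $n_j$ with $\operatorname{dist}(n_j\alpha,\Z)\le n_j^{-j-3}$. Let $\varphi$ have Fourier coefficients $e^{\pm2\pi in_j\alpha}-1$ at $\pm n_j$, and no others. Then $\varphi$ is $C^\infty$ and $C^1$-small, so \eqref{skew} defines a twist map $f$. It is minimal by Furstenberg's theorem \cite{Fu}.

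Suppose that a homeomorphism $(H_1,H_2)$ conjugates $f$ to $\Aff$. The circle-valued function $H_2-y$ is $f$-invariant, hence constant. The same then holds for $H_1(x+a,y)-H_1(x,y)$, for each $a$. So $H_1=\pm x+b(y)$. The conjugacy equation now makes $\varphi$ the sum of a constant and the coboundary of a continuous real function. That function would have Fourier coefficients of modulus $1$ at every $n_j$, which is impossible. \qed

\subsection{Proof of Theorem~\ref{thm:C}}

\emph{Sketch of the proof.} We use successive conjugations, in the spirit of Anosov and Katok \cite{AnK}. Each one stretches a segment of the circle $\{y=0\}$ slightly, and is switched on and off slowly along a long tower. The total stretching diverges, while the perturbations of the map have disjoint supports and tend to the identity in $C^1$.

\medskip
Write $A=\Aff$. For a large $k_0$ put $r_k=(k+k_0)^{-2}$ and $a_k=\log(r_{k-1}/r_k)$. Then $\sum_{k\ge0}r_k<\frac18$, the $a_k$ are uniformly small, and $a_k\to0$. Cutting off the Hamiltonian $xy$ gives an area-preserving flow $\psi^a$, supported in $(-2,2)\times(-1,1)$, such that $\psi^{-a}(x,0)=(e^{-a}x,0)$ for $|x|\le1$ and $a\ge0$.

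\step{Part 1. The inductive step.} At step $k\ge1$, take a very large denominator $q$ of a convergent of $\alpha$. Put $\eps=1/(8q)$ and $T=\lfloor r_{k-1}q\rfloor$. Since $\operatorname{dist}(j\alpha,\Z)>1/(2q)$ for $0<j<q$, the strips $S_t=\{|y-t\alpha|\le\eps\}$, for integers $|t|\le T+1$, are disjoint. Their total area is at most $r_{k-1}$. Let $\Omega_k$ be the union of the strips of steps $1,\dots,k$. It has area less than $\frac18$.

Call $t$ \emph{free} if $S_t\cap\Omega_{k-1}=\emptyset$. By equidistribution, for large $q$ each of $[-T,-T/2)$ and $[T/2,T)$ contains at least $T/4$ free times. Choose numbers $b_t$ with $b_0=a_k$ and $b_t=0$ for $|t|\ge T$, such that $b_{t+1}-b_t$ vanishes except at these free times, where its modulus is at most $4a_k/T$.

Let $\psi_k^a$ be $\psi^a$ conjugated by $(x,y)\mapsto(r_{k-1}x,\eps y)$. Define
\[
h_k=A^t\psi_k^{b_t}A^{-t},\qquad P_k=A^t\psi_k^{\,b_{t+1}-b_t}A^{-t}\qquad\text{on }S_t ,
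\]
and let both maps be the identity elsewhere. Then $h_kAh_k^{-1}=AP_k$. In the rescaled coordinates, $A^t$ is a translation composed with a bounded shear. So the $C^1$ distance from $P_k$ to the identity is at most $C(a_k/T)(r_{k-1}/\eps)\le Ca_k$.

\step{Part 2. The limit.} Put $H_k=h_1\cdots h_k$ and $f_k=H_kAH_k^{-1}$. The support of $P_k$ lies in $\Omega_k\setminus\Omega_{k-1}$, so $P_k$ commutes with $H_{k-1}$, and $f_k=AP_1\cdots P_k$. These supports are disjoint and $a_k\to0$. Hence $f_k$ converges in $C^1$ to an area-preserving map $f$, which is as close to $A$ as we wish, and so is a twist map.

The map $h_k$ changes $y$ by at most $2\eps$, and we may take the sum of these numbers to be less than $1$. Then $|p_2\widehat f_k^{\,n}(z)-p_2(z)-n\alpha|\le2$ for all $k,n,z$. The same holds for $f$, so $\rho_V(\widehat f)=\{\alpha\}$.

\step{Part 3. A proximal pair.} Let $I=[-r_0,r_0]\times\{0\}$, so that $H_k^{-1}(I)=[-r_k,r_k]\times\{0\}$. After step $k$, choose $t_k>0$ such that the circle $\{y=t_k\alpha\}$ misses $\Omega_k$. Then $f_k^{t_k}(I)$ has length $2r_k$. At all later steps, require $T>2t_k$. For $0\le t\le t_k$, the set $f_k^t(I)$ lies in $\Omega_k\cup\{y=t\alpha\}$, which misses the support of every $P_j$ with $j>k$. So $f^{t_k}(I)=f_k^{t_k}(I)$, and the endpoints of $I$ show that $f$ is not distal.

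Skew rotations are distal, so $f$ is not conjugate to one. Finally, subsection 3.3 of \cite{AL} proves that a map with a Lipschitz invariant foliation is distal, so the foliation of $f$ is not Lipschitz. \qed

\begin{thebibliography}{99}\small

\bibitem{AL} S. Addas-Zanata and J. Lazaro Aguirre, \emph{Foliations and minimality for twist maps}, arXiv:2609.27102 (2026).

\bibitem{AnK} D. Anosov and A. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

\bibitem{AZ} M.-C. Arnaud and M. Zavidovique, \emph{Actions of symplectic homeomorphisms/diffeomorphisms on foliations by curves in dimension 2}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem{AK} A. Avila and R. Krikorian, \emph{Monotonic cocycles}, Invent. Math. 202 (2015).

\bibitem{BFG} T. Bakaryan, R. Ferreira and D. Gomes, \emph{Uniform estimates for the planning problem with potential}, arXiv:2003.02591.

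\bibitem{BP} M. Bialy and L. Polterovich, \emph{Hopf type rigidity for Newton equations}, Math. Res. Lett. 2 (1995).

\bibitem{Br} F. Browder, \emph{Real analytic functions on product spaces and separate analyticity}, Canad. J. Math. 13 (1961).

\bibitem{CMP} P. Cardaliaguet, S. Munoz and A. Porretta, \emph{Free boundary regularity and support propagation in mean field games and optimal transport}, J. Math. Pures Appl. 190 (2024).

\bibitem{CK} H. Corr\^ea and A. Kocsard, \emph{Bounded vertical deviations and irrational circle factors in Dehn twist classes}, arXiv:2609.11627 (2026).

\bibitem{DP} N. Dairbekov and G. Paternain, \emph{Entropy production in Gaussian thermostats}, Comm. Math. Phys. 269 (2007).

\bibitem{EG} L. C. Evans and D. Gomes, \emph{Effective Hamiltonians and averaging for Hamiltonian dynamics I}, Arch. Ration. Mech. Anal. 157 (2001).

\bibitem{Fr} K. Fr\k{a}czek, \emph{Linear growth of the derivative for measure-preserving diffeomorphisms}, Colloq. Math. 84/85 (2000).

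\bibitem{Fu} H. Furstenberg, \emph{Strict ergodicity and transformation of the torus}, Amer. J. Math. 83 (1961).

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{He} M. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979).

\bibitem{Ho} E. Hopf, \emph{Closed surfaces without conjugate points}, Proc. Nat. Acad. Sci. USA 34 (1948).

\bibitem{JT} T. J\"ager and F. Tal, \emph{Irrational rotation factors for conservative torus homeomorphisms}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem{MM} N. Mimikos-Stamatopoulos and S. Munoz, \emph{Regularity and long time behavior of one-dimensional first-order mean field games and the planning problem}, arXiv:2204.06474.

\bibitem{Mo} J. Moser, \emph{Monotone twist mappings and the calculus of variations}, Ergodic Theory Dynam. Systems 6 (1986).

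\bibitem{PSU} G. Paternain, M. Salo and G. Uhlmann, \emph{Geometric Inverse Problems, with Emphasis on Two Dimensions}, Cambridge University Press, 2023.

\bibitem{PU} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. 161 (2005).

\bibitem{Yo} J.-C. Yoccoz, \emph{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ec. Norm. Sup\'er. 17 (1984).

\end{thebibliography}
\end{document}
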